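\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{Finite-time singularities in two-phase Stokes flow\\
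driven by surface tension, at every viscosity ratio}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that three-dimensional two-phase Stokes flow driven by surface tension
alone can become singular in finite time, for every pair of positive
viscosities. The initial interface is smooth, closed and connected, and it may
be arbitrarily close to a round sphere in area and in Hausdorff distance. The
curvature blows up at a single point, at the scale-invariant rate $(T-t)^{-1}$,
and the topology changes: all handles of the interface collapse at once and
leave a Lipschitz sphere. The singularity is a small bubble that empties through
the holes of a Scherk tower. The proof combines a localized energy estimate, a
cell problem for the flux through the holes, and a two-parameter shooting
argument.
\end{abstract}

\section{Introduction}

A drop of one viscous fluid suspended in another relaxes under surface tension.
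When inertia is negligible, the motion is a nonlocal gradient flow of the
interfacial area. Let $\Omega\subset\R^3$ be a smooth bounded domain, and let a
closed surface $\Gamma(t)\subset\Omega$ separate the drop $E_1(t)$ from the
ambient fluid $E_2(t)$. With the stress $\sigma=-pI+2\nu\D u$, where
$\nu=\nu_i>0$ in $E_i$, the equations are
\begin{subequations}\label{eq:PDE}
\begin{align}
\nabla\cdot\sigma=0,\qquad \nabla\cdot u&=0
 &&\text{in }\Omega\setminus\Gamma(t),\\
[\![u]\!]=0,\qquad [\![\sigma n]\!]&=\gamma_0Hn &&\text{on }\Gamma(t),\\
V_\Gamma&=u\cdot n &&\text{on }\Gamma(t),\\
u&=0 &&\text{on }\partial\Omega .
\end{align}
\end{subequations}
Here $n$ points out of the drop, $H=\nabla_\Gamma\cdot n$, $V_\Gamma$ is the
normal velocity, and $[\![\cdot]\!]$ is the outer trace minus the inner one.
A change of the time unit gives $\gamma_0=1$, which we assume throughout.

Smooth solutions exist for a short time, and for all time near a sphere in a
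strong norm; see Pr\"uss and Simonett \cite{PS}, and \cite{MP} for unbounded
planar interfaces. Bai, Garcke and Veerapaneni \cite{BGV} recently proved that
an iso-parametric finite element method for \eqref{eq:PDE} converges on every
interval on which the exact solution is smooth. Both theories lead to the same
question: can a smooth solution cease to exist?

Asymptotics, computations and experiments on the pinch-off of threads indicate
that it can \cite{LS,CBEN,SL}, but we know of no published proof for
\eqref{eq:PDE}. The rigorous results closest to the question concern other
models. For a single viscous fluid with a free surface, the surface may touch
itself while it remains smooth; see \cite{CCFGG,CS} and, with surface tension,
Giga and Gu \cite{GG}. Such a splash needs an empty gap, whereas in
\eqref{eq:PDE} every gap is filled with viscous fluid. Luo and Yang \cite{LY}
obtain a collapsing cavity for an inviscid fluid, and Wheeler \cite{Wh} proves
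pinch-off for surface diffusion, which is a local flow.

We show that \eqref{eq:PDE} has finite-time singularities for all
$\nu_1,\nu_2>0$, without any external force (Theorem~\ref{thm:main}). The
similarity profiles of thread pinch-off contain no small parameter when the
viscosities are comparable, so we use a different mechanism.
\begin{itemize}
\item A sphere of radius $r$ that crosses a plane is an equilibrium. Replace the
circle of intersection by $K$ periods of a Scherk tower. The result is a smooth
embedded interface, and each of the two chambers inside the sphere is connected
to the exterior by $K$ holes of size $r/K$. The Laplace pressure, of order
$1/r$, drives a flux of order $K(r/K)^3/r$ through the holes. Hence
\begin{equation}\label{eq:heur}
\dot r\approx-cK^{-2}.
\end{equation}
For large $K$ this motion is slow enough to keep the interface near an
equilibrium at every length scale, and yet $r$ vanishes in finite time.
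\item Two instabilities have to be removed. The first is the negative direction
of the Scherk tower. The second is the drift of the angle between sphere and
plane, since the chambers empty at different rates. For $\nu_1\ne\nu_2$ no
symmetry exchanges the fluids, so neither can be excluded by symmetry. We prove
that neither deviation can be reversed once it is large, and then choose the
initial surface by a topological argument.
\end{itemize}
The geometry is borrowed from the desingularization method of Kapouleas
\cite{Ka}. A sphere and a plane were desingularized by Kapouleas, Kleene and
M{\o}ller \cite{KKM} and by Nguyen \cite{Ng} to construct self-shrinkers of mean
curvature flow conjectured by Ilmanen. There the sphere shrinks by itself. Here
it is stationary, and the collapse is caused by the holes. The analysis of this
dynamics rests on three estimates.
\begin{itemize}
\item The influence of the bubble on the rest of the interface decays almost
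quadratically (Lemma~\ref{lem:far}). This localizes the energy identity with an
error below the dissipation $K^{-2}$ of the drainage. We use the compactness
method of Avellaneda and Lin \cite{AL} and the scaling method of Simon
\cite{Si}.
\item A pressure estimate that is uniform in $K$ (Lemma~\ref{lem:pressure})
bounds the dissipation from below and yields an inequality of \L{}ojasiewicz
type (Lemma~\ref{lem:loj}).
\item On average in time, the fluxes are given by a Stokes problem around the
Scherk tower (Lemma~\ref{lem:angle}). Crude bounds for this problem at small
angles determine the direction of the drift for all viscosities.
\end{itemize}
The final shooting argument is of the kind used for semilinear blow-up in
\cite{BK,MZ}.

Section~\ref{sec:notation} fixes the notation and recalls the Scherk towers.
Section~\ref{sec:main} defines the reference surfaces and states the results.
Section~\ref{sec:cons} measures how far these surfaces are from equilibrium.
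Section~\ref{sec:stab} contains the dynamical estimates,
Section~\ref{sec:shape} turns them into pointwise bounds, and
Section~\ref{sec:proof} completes the proof. Two auxiliary lemmas are proved in
the appendices.

\section{Basic notation}\label{sec:notation}

\subsection{Weak formulation and local theory}

We write $x=(x',x_3)$, denote the azimuth by $\vartheta$, and set
$Z_\varrho=\{|x'|<\varrho,\ |x_3|<\varrho\}$. The second fundamental form is
$A$. At each time,
\begin{equation}\label{eq:weak}
\int_\Omega\sigma:\nabla v=-\int_\Gamma Hn\cdot v=-\int_\Gamma\nabla_\Gamma\cdot v
\qquad\forall v\in H^1_0(\Omega)^3 .
\end{equation}
The equations are invariant under $(x,t)\mapsto(\lambda x,\lambda t)$, with $u$
unchanged. Away from $\partial\Omega$ they are also invariant under
time-dependent translations.

By \cite[Chapter~12]{PS}, for large $q$ the problem \eqref{eq:PDE} generates a
local semiflow on the closed embedded surfaces of class $W^{3-2/q,q}$ in
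$\Omega$, and smooth data give smooth solutions. We take $q>8$. Thus the
solution is unique, inherits the symmetries of the data, and depends on them
continuously in $C^{2,1/2}$ on compact time intervals. It can be continued while
it is bounded in $C^{3,1/2}$, uniformly embedded, and away from
$\partial\Omega$.

For the flat interface $\{x_3=0\}$, the flow with normal velocity $g$ is given,
after a Fourier transform in $x'$, by
\[
\widehat{w[g]}(k,x_3)=\bigl(-ikx_3,\ 1+|k||x_3|\bigr)e^{-|k||x_3|}\,\hat g(k).
\]
Its shear stress vanishes on the interface, and for divergence-free $v$
\begin{equation}\label{eq:flat}
\int_{\R^3}2\nu\,\D w[g]:\D v=\frac1{c_*}\int_{\R^2}v_3(\cdot,0)\,|\nabla|g,
\qquad c_*=\frac1{2(\nu_1+\nu_2)} .
\end{equation}
The linearized flow is therefore $\partial_th+c_*|\nabla|h=0$. We need a local
form of its smoothing property.

\begin{lemma}\label{lem:smooth}
For each $k\ge2$ there are $\lambda_0,C>0$ with the following property. Let
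$-1\le t_0\le0$. Suppose that for $t_0\le t\le0$ the interface of a smooth
solution in $Z_2$ is a graph $x_3=h(x',t)$, with
\[
\|h(t)\|_{C^{k,1/2}}+\|u(t)\|_{H^1(Z_2)}\le\lambda\le\lambda_0 .
\]
If $t_0=-1$, or if $\|h(t_0)\|_{C^{k+1,1/2}}\le\lambda$, then
$\|h(0)\|_{C^{k+1,1/2}(|x'|<1)}\le C\lambda$.
\end{lemma}
\begin{proof}
See Appendix~\ref{app:smooth}.
\end{proof}

\subsection{Scherk towers}

Let $\cY=\R^2\times(\R/2\pi\mathbb Z)$, with coordinates $(y,s)$. For
$0<\theta<\pi$ put
\begin{equation}\label{eq:F}
F_\theta(a,b,s)=\cos^2\tfrac\theta2\,\cosh(a+b)-\sin^2\tfrac\theta2\,\cosh(a-b)-\cos s ,
\end{equation}
where $a=y_2/\sin\theta$ and $b=-y_1-y_2\cot\theta$. The functions
$\xi_1=(a+b)\cos\frac\theta2$ and $\xi_2=(a-b)\sin\frac\theta2$ are orthonormal
coordinates in the $y$-plane. The set $S_\theta=\{F_\theta=0\}$ is Scherk's
singly periodic minimal surface; see \cite{Ka}. It is a sphere with four
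punctures. Its four wings converge exponentially, with all derivatives, to the
half-planes
\begin{equation}\label{eq:wings}
\tanh a=-\cos\theta\,\sgn b\quad(|b|\to\infty),\qquad
\tanh b=-\cos\theta\,\sgn a\quad(|a|\to\infty).
\end{equation}
It separates the connected regions $\cY_1=\{F_\theta>0\}$ and
$\cY_2=\{F_\theta<0\}$, which lie within bounded distance of the double wedges
$\{ab>0\}$ and $\{ab<0\}$. The reflections in $\xi_1$, $\xi_2$ and $s$ preserve
both regions.

The Gauss map is a conformal diffeomorphism onto the unit sphere minus four
points. As in \cite{MR,Ka}, it transforms
\[
Q_S(\phi)=\int_{S_\theta}|\nabla\phi|^2-|A|^2\phi^2
\qquad\text{into}\qquad
\int_{\mathbb S^2}|\nabla\phi|^2-2\phi^2 .
\]
In particular $\int_{S_\theta}|A|^2=8\pi$. Since points have zero capacity,
spherical harmonics give the following facts.

\begin{lemma}\label{lem:scherk}
Let $\phi\in H^1_{\rm loc}(S_\theta)$ be even in $s$, with $\nabla\phi\in L^2$.
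If $\int|A|^2\phi=0$, then $Q_S(\phi)\ge0$, with equality only if
$\phi=e\cdot n$ for a vector $e$ in the $y$-plane. If
$\Delta\phi+|A|^2\phi=0$, then $\int|A|^2\phi=0$.
\end{lemma}

\subsection{Conductances}

Let $\cV_\theta$ be the space of divergence-free fields
$\Psi\in H^1_{\rm loc}(\cY)^3$ with $\nabla\Psi\in L^2$ that are tangent to
$S_\theta$ and equivariant under $s\mapsto-s$. The wings have two independent
normals, and the $s$-component of $\Psi$ is odd in $s$. Hence the trace and
Poincar\'e inequalities give
\begin{equation}\label{eq:cell-poinc}
\int_{R<|y|<2R}|\Psi|^2\le C_\theta R^2\int_{R<|y|<2R}|\nabla\Psi|^2
\qquad\text{for large }R .
\end{equation}
With $\nu=\nu_i$ on $\cY_i$, the form
$\mathsf a(U,\Psi)=\int_\cY2\nu\,\D U:\D\Psi$ satisfies
$\mathsf a(\Psi,\Psi)\ge\min_i\nu_i\,\|\nabla\Psi\|_{L^2}^2$ and makes
$\cV_\theta$ a Hilbert space. Let $J_i(\Psi)$ be the flux of $\Psi$ through the
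bounded cross-section $\cY_i\cap\{\xi_i=0\}$, counted out of the wedge in which
$b>0$. The conductances are
\[
\cC_i(\theta)=\sup_{0\ne\Psi\in\cV_\theta}\frac{J_i(\Psi)^2}{\mathsf a(\Psi,\Psi)} .
\]
They will be compared with the volumes of the two spherical caps with base radius
$1$ and contact angles $\theta$ and $\pi-\theta$:
\[
\omega_1(\theta)=\tfrac\pi6\tan\tfrac\theta2\,\bigl(3+\tan^2\tfrac\theta2\bigr),\qquad
\omega_2(\theta)=\omega_1(\pi-\theta),\qquad
\omega=\omega_1+\omega_2=\frac{4\pi}{3\sin^3\theta}.
\]

\begin{lemma}\label{lem:cond}
{\rm(i)} If $U\in\cV_\theta$, $\kappa\in\R$ and
$\mathsf a(U,\cdot)=\kappa(J_1+J_2)$ on $\cV_\theta$, then
$J_i(U)=\kappa\,\cC_i(\theta)$.

{\rm(ii)} There is $\theta_0=\theta_0(\nu_1,\nu_2)\in(0,\pi/6)$ such that
$\cC_1/\omega_1-\cC_2/\omega_2$ is positive for $\theta\le2\theta_0$ and
negative for $\theta\ge\pi-2\theta_0$.
\end{lemma}
\begin{proof}
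See Appendix~\ref{app:cond}.
\end{proof}

From now on $\theta_0$ is fixed, $\theta\in[\theta_0,\pi-\theta_0]$, and
$\kappa=2\sin\theta$.

\section{Reference surfaces and the main results}\label{sec:main}

\subsection{Reference surfaces}

Let $\Omega$ be rotationally symmetric about the $x_3$-axis. Let
$\Gamma_*\subset\Omega$ be a smooth embedded sphere with the same symmetry that
is flat near one of its poles. After a similarity, we may assume that
$Z_4\subset\Omega$ and that the region enclosed by $\Gamma_*$ meets $Z_4$ in
$\{x_3<0\}$.

Let $K$ be a large integer. \emph{Symmetric} will mean invariant under
$\vartheta\mapsto\vartheta+2\pi/K$ and $\vartheta\mapsto-\vartheta$. Near the
unit circle $\mathbb S^1=\{|x'|=1,\ x_3=0\}$ we use the \emph{core coordinates}
$(y,s)\in\cY$, and everywhere the length scale $\rho$, given by
\[
y=K(|x'|-1,\,x_3),\qquad s=K\vartheta,\qquad
\rho(x)=K^{-1}+\dist(x,\mathbb S^1).
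\]
In a small fixed neighbourhood of $\mathbb S^1$, define $\Sigma_\theta$ by the
equation $F_\theta(a,b,s)=0$, where now
\begin{equation}\label{eq:ab}
a=\frac{Kx_3}{\sin\theta},\qquad b=\frac K2\bigl(1-|x|^2-2x_3\cot\theta\bigr).
\end{equation}
The set $\{a=0\}$ is a plane, and $\{b=0\}$ is a sphere of mean curvature
$\kappa$ that meets it along $\mathbb S^1$ at the angle $\theta$. In the outer
half of the neighbourhood, the four sheets of $\Sigma_\theta$ are graphs of size
$O(e^{-cK})$ over the planes and spheres \eqref{eq:wings}. We cut these graphs
off and continue by the planes and spheres themselves.

This gives a smooth, embedded, symmetric surface. It consists of a Scherk tower,
an upper cap, a lower cap, a flat disc and a flat end. The first fluid fills the
upper chamber and the lower exterior region. The second fills the lower chamber
and the upper exterior region. In core coordinates, $\Sigma_\theta$ is
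$O(1/K)$-close to $S_\theta$ on compact sets, with all derivatives.

For small $r>0$ and small $z$, we join the flat end of $ze_3+r\Sigma_\theta$ to
the vertical translate of $\Gamma_*$ whose flat part has the same height. We call
the resulting closed surface $\Sigma[r,z,\theta]$. It is made of four discs and
$K$ periods of the tower, so its Euler characteristic is $4-2K$ and its genus is
$K-1$.

The coordinates $(x-ze_3)/r$ are called \emph{normalized} and are again denoted
by $x$. In them, the reference surface has a tubular neighbourhood of width
$c_0\rho$, and on each ball $B_{c_0\rho(x)}(x)$ centred on it, it is a graph with
uniformly bounded scale-invariant derivatives. For a function $\vp$ on this
surface, $|\vp|_k$ denotes the supremum over these balls of the $C^{k,1/2}$ norm
of $\vp/\rho(x)$, with lengths measured in units of $\rho(x)$.

\subsection{Blow-up theorem}

\begin{theorem}\label{thm:main}
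Let $\nu_1,\nu_2>0$, and let $\Omega$ and $\Gamma_*$ be as above. There are
constants $K_0$ and $C$ such that the following holds for all $K\ge K_0$ and
$0<r_0\le e^{-K}$. There is a smooth, closed, connected, embedded surface
$\Gamma^0$ of genus $K-1$, equal to $\Gamma_*$ outside $Z_{Cr_0}$, for which the
maximal smooth solution of \eqref{eq:PDE} has a finite lifespan $T$. Moreover:
\begin{enumerate}
\item[\rm(i)] $C^{-1}K^2r_0\le T\le CK^2r_0$, and
\[
\frac{K^3}{C(T-t)}\le\max_{\Gamma(t)}|A|\le\frac{CK^3}{T-t}\qquad(0\le t<T).
\]
\item[\rm(ii)] In normalized coordinates, $\Gamma(t)$ is the normal graph over
some $\Sigma[r(t),z(t),\theta(t)]$ of a function with $|\vp|_2\le K^{-1/C}$, and
$C^{-1}(T-t)\le K^2r(t)\le C(T-t)$.
\item[\rm(iii)] As $t\uparrow T$, the interface converges in Hausdorff distance,
and smoothly away from one point, to an embedded Lipschitz sphere.
\end{enumerate}
\end{theorem}

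\begin{corollary}\label{cor:sphere}
Let $\Omega$ be a ball and $\mathbb S\subset\Omega$ a concentric sphere. For all
$\nu_1,\nu_2,\epsilon>0$ there is a smooth closed connected interface that is
within $\epsilon$ of $\mathbb S$ in Hausdorff distance and in area, and whose
curvature blows up before time $\epsilon$.
\end{corollary}
\begin{proof}
Flatten a small polar cap of $\mathbb S$ to obtain $\Gamma_*$, and apply the
theorem with $r_0$ small.
\end{proof}

\begin{remark}
The smoothness hypothesis in \cite{BGV} is thus a real restriction in three
dimensions, and small excess energy does not imply it. The Lagrangian flow map,
which carries the mesh in that method, cannot remain uniformly bi-Lipschitz up
to $T$, because the limit surface is not homeomorphic to $\Gamma^0$.
\end{remark}

\begin{remark}
The initial surface is selected from a two-parameter family, and no stability of
the singularity is claimed. The theorem does not cover the pinch-off of threads,
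initial surfaces of genus zero, or the planar problem.
\end{remark}

\section{Consistency analysis}\label{sec:cons}

We work in normalized coordinates unless stated otherwise, and we put
\begin{equation}\label{eq:param}
\Lambda=K^{4/5},\qquad \tau=K^{17/20},\qquad \eta=K^{-11/20},\qquad
\delta=\eta\sqrt K=K^{-1/20},\qquad \eps=\frac1{\log K}.
\end{equation}
They are, in this order, the radius at which the energy is cut off, the length of
a time window, the size of the error in the energy norm, its size in the core,
and a crude pointwise bound. Constants do not depend on $K$, $r_0$, $\theta$ or
time. The symbol $o(\cdot)$ refers to $K\to\infty$ and is uniform in all other
variables. Such a statement may therefore be proved along subsequences of an
arbitrary sequence with $K\to\infty$, on which we may assume that $\theta$
converges.

\subsection{Chamber volumes and localized energy}

Let $\chi$ be smooth, with $\chi=0$ on $(-\infty,-1]$ and $\chi=1$ on
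$[1,\infty)$. With $e_0=\frac14\sin\theta_0$, set
\[
l_1=x_3+e_0(1-|x|^2),\qquad l_2=-x_3+e_0(1-|x|^2),\qquad
\chi_i=\chi(Kl_i),\qquad m=\chi_1-\chi_2 .
\]
These functions do not depend on $\theta$. Fix $L$ so that $Z_{L/2}$ contains
the supports of the $\chi_i$ and the non-flat part of every $\Sigma_\theta$.

By \eqref{eq:ab}, $Kl_1$ is a positive combination of $a$ and $b$, and $Kl_2$ is
a positive combination of $-a$ and $b$. Hence $|l_i|\ge c\rho-C/K$ in
$E_i\cap Z_L$, both for $\Sigma_\theta$ and for every normal graph over it with
$|\vp|_2\le\eps$. Inside $E_i$, the function $\chi_i$ therefore equals $1$ in the
chamber and $0$ in the exterior region. The transition takes place in a tube
$\cT=\{|y|\le C\}$, whose volume is $O(K^{-2})$.

Let $\zeta(x)=\zeta_0(|x'|/\Lambda)\zeta_0(|x_3|/\Lambda)$, where $\zeta_0$ is
smooth and nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For
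a graph $\Gamma$ as above we define
\begin{gather*}
V_i=\int_{E_i}\chi_i,\qquad V=V_1+V_2,\qquad I(V)=(36\pi V^2)^{1/3},\\
\cA=\int_\Gamma\zeta-\int_{\R^2}\zeta(x',0)\dd x',\qquad \cE=\cA-I(V).
\end{gather*}
Note that $I'(\omega)=\kappa$, $I''(\omega)=-\kappa/(3\omega)$ and $3VI'=2I$. We
write $\cE_\theta$ for the energy of $\Sigma_\theta$.

\begin{lemma}\label{lem:cons}
On $\Sigma_\theta$ we have $|A|\le C(1+Ke^{-cK\rho})$ and $|H-\kappa m|\le C$.
Where $\rho\ge CK^{-1}\log K$, we have $|H-\kappa m|\le C/K$. Furthermore,
\begin{equation}\label{eq:cons}
V_i(\Sigma_\theta)=\omega_i(\theta)+O(K^{-1}),\qquad
|\cE_\theta|+|\partial_\theta\cE_\theta|\le CK^{-1}\log K .
\end{equation}
\end{lemma}
\begin{proof}
Near $\mathbb S^1$, the functions $(a,b,s)/K$ are smooth coordinates that do not
depend on $K$. The exponential decay of the wings gives the bound on $A$. Pull
back $K^{-2}$ times the flat metric of $\cY$ by these coordinates. The resulting
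metric is independent of $K$ and is Euclidean along $\mathbb S^1$, and the tower
is minimal for it. Thus $|H|\le C(1+\rho|A|)\le C$.

Where $\rho\ge CK^{-1}\log K$, the sheets are $O(1/K)$-close in $C^2$ to the
sphere or the plane. There $m$ equals $1$ on the upper cap, $-1$ on the lower
cap, and $0$ on the flat parts. This matches the orientation of $n$ and gives the
bound on $H-\kappa m$. The rest of $\Sigma_\theta$ has area $O(K^{-1}\log K)$,
and all of it lies within distance $C/K$ of the sphere and the plane. The bounds
on $V_i$ and $\cE_\theta$ follow. Finally, $\partial_\theta\cE_\theta$ is the
integral over $\Sigma_\theta\cap Z_L$ of $H-I'(V)m$ against a bounded normal
velocity.
\end{proof}

\subsection{Expansion of the energy}

For functions on $\Sigma_\theta$ we set
\begin{align*}
\|\vp\|^2&=\int_{\Sigma_\theta}\zeta|\nabla\vp|^2+\int_{\Sigma_\theta\cap Z_L}\rho^{-2}\vp^2,\\
Q(\vp)&=\int_{\Sigma_\theta}\bigl(\zeta|\nabla\vp|^2-|A|^2\vp^2\bigr)
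+\frac{\kappa}{3\omega}\Bigl(\int_{\Sigma_\theta}m\vp\Bigr)^2 .
\end{align*}
Then $|Q(\vp)|\le C\|\vp\|^2$. The one-dimensional Hardy inequality along the
wings gives
\begin{equation}\label{eq:hardy}
\|\vp\|^2\le C\int_{\Sigma_\theta}\zeta|\nabla\vp|^2+CK^2\int_{\Sigma_\theta\cap\cT}\vp^2 .
\end{equation}

\begin{lemma}\label{lem:exp}
Fix $M$, and let $\|\vp\|\le M\eta$ and $|\vp|_2\le\eps$. If $e(\lambda)$ is the
energy $\cE$ of the graph of $\lambda\vp$, then
$e'(\lambda)=\lambda Q(\vp)+o(\eta^2)$ for $0\le\lambda\le1$. In particular,
\begin{equation}\label{eq:exp}
\cE=\cE_\theta+\tfrac12Q(\vp)+o(\eta^2)=O(K^{-1}\log K).
\end{equation}
Also,
\begin{equation}\label{eq:vol}
V_1=\omega_1+\int_{\Sigma_\theta}\chi_1\vp+O(K^{-1}),\qquad
V_2=\omega_2-\int_{\Sigma_\theta}\chi_2\vp+O(K^{-1}).
\end{equation}
\end{lemma}
\begin{proof}
Along the normal segments under consideration, $\zeta$ is constant. So is
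$\chi_i$, except in $\cT$, where $|\nabla\chi_i|\le CK$. Since
$K\int_{\Sigma_\theta\cap\cT}\vp^2\le CK^{-1}\|\vp\|^2$, the area and volume
elements of a normal graph give
\begin{align*}
\partial_\lambda\cA&=\int H\vp+\lambda\int\bigl(\zeta|\nabla\vp|^2+(H^2-|A|^2)\vp^2\bigr)+O(\eps\eta^2),\\
\partial_\lambda V&=\int m\vp+\lambda\int mH\vp^2+O(\eps\eta^2),\\
I'(V)&=\kappa-\frac{\kappa\lambda}{3\omega}\int m\vp+O(K^{-1}).
\end{align*}
By Lemma~\ref{lem:cons}, $\int(H-\kappa m)\vp=O(\eta/K)$ and
$\int H(H-\kappa m)\vp^2=o(\eta^2)$. Since $\eta^2\ll K^{-1}\ll\eta$, the formula
for $e'$ follows. The same computation for each chamber gives \eqref{eq:vol}.
\end{proof}

\subsection{Core limits and coercivity}

Consider a sequence of symmetric functions with $\|\vp\|\le M\eta$. In core
coordinates, $K\vp/\delta$ is bounded in $H^1_{\rm loc}$. Along a subsequence it
converges, weakly in $H^1_{\rm loc}$ and strongly in $L^2_{\rm loc}$, to a
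\emph{core limit} $\hat\vp$ on $S_\theta$. This limit is even in $s$ and has a
finite Dirichlet integral. By Lemma~\ref{lem:cons},
\begin{equation}\label{eq:beta}
\beta:=\frac1{8\pi\delta}\int_{\Sigma_\theta}|A|^2\vp\ \longrightarrow\
\frac1{8\pi}\int_{S_\theta}|A|^2\hat\vp .
\end{equation}
Indeed, by the Cauchy--Schwarz inequality the region $\rho\ge R/K$ contributes at
most $C(e^{-cR}+K^{-1/2})$. The number $\beta$ measures the unstable mode of the
tower.

For $G\in C_c^\infty(\cY)$, let $\cM_G=\int_{E_1}G\dd y\dd s$, the integral being
taken over one period. If also $|\vp|_2\le\eps$, then
\begin{equation}\label{eq:moment}
\cM_G(\Gamma)-\cM_G(\Sigma_\theta)=\delta\Bigl(\int_{S_\theta}G\hat\vp+o(1)\Bigr).
\end{equation}
Fix a radial function $f\in C_c^\infty(\R^2)$ such that the $2\times2$ matrix
\begin{equation}\label{eq:matrix}
\int_{\cY_1}\partial_j\partial_kf(y)=\int_{S_\theta}n_k\,\partial_jf
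\end{equation}
is invertible for all $\theta\in[\theta_0,\pi-\theta_0]$. One may take
$f=\zeta_0(|y|/R)$ with $R$ large. As $R\to\infty$, the matrix tends to its value
on the double wedge, which is $4\pi\sin\theta\,\mathrm{diag}(1,-1)$ in the
coordinates $\xi$.

\begin{lemma}\label{lem:coer}
There is $C_0$ such that, for large $K$ and all symmetric $\vp$,
\[
\|\vp\|^2\le C_0Q(\vp)+C_0^2\bigl(|L_0\vp|^2+|L_1\vp|^2+|L_2\vp|^2\bigr),
\]
where
\[
L_0\vp=8\pi\beta\eta,\qquad
L_1\vp=K^{3/2}\int_{\Sigma_\theta}(\nabla f)(y)\,\vp,\qquad
L_2\vp=\int_{\Sigma_\theta}\Bigl(\frac{\chi_1}{\omega_1}+\frac{\chi_2}{\omega_2}\Bigr)\vp .
\]
\end{lemma}
\begin{proof}
Otherwise there is a sequence with $K\to\infty$, $\|\vp\|=\eta$,
$L_j\vp=o(\eta)$ and $Q(\vp)\le o(\eta^2)$. Let $\hat\vp$ be a core limit. Away
from $\mathbb S^1$, the functions $\vp/\eta$ converge weakly to a function
$\bar\vp$ on the sphere and the plane. Its traces on $\mathbb S^1$ vanish because
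of the weight $\rho^{-2}$.

On the intermediate region $R/K\le\rho\le1/R$, the quantity $\rho^2|A|^2$ is
small for large $R$. Hence the terms of $\eta^{-2}Q$ without derivatives converge
to the sum of their two limits. With $\phi=m\bar\vp$ on the sphere, lower
semicontinuity gives
\[
Q_S(\hat\vp)+\int_{\rm plane}|\nabla\bar\vp|^2+
\Bigl[\int_{\rm sphere}\Bigl(|\nabla\phi|^2-\frac{\kappa^2}2\phi^2\Bigr)
+\frac\kappa{3\omega}\Bigl(\int_{\rm sphere}\phi\Bigr)^2\Bigr]\le0 .
\]
The first term is nonnegative by Lemma~\ref{lem:scherk} and the condition on
$L_0$. By expansion in spherical harmonics, the bracket is nonnegative and
vanishes only for affine $\phi$. Thus all three terms vanish.

It follows that $\hat\vp=e\cdot n$, and the condition on $L_1$ together with
\eqref{eq:matrix} gives $e=0$. It also follows that $\bar\vp=0$ on the plane and
$\bar\vp=c|x_3|$ on the sphere, and the condition on $L_2$ gives $c=0$. So the
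terms of $Q$ without derivatives are $o(\eta^2)$, and then so is
$\int\zeta|\nabla\vp|^2$. This contradicts \eqref{eq:hardy}.
\end{proof}

\section{Stability analysis}\label{sec:stab}

\subsection{Initial data and bootstrap hypothesis}

Fix $\psi=\zeta_0(|y|/R)$, with $R$ so large that $Q_S(\psi)<0$ and
$\int_{S_\theta}|A|^2\psi\ge6\pi$ for all $\theta\in[\theta_0,\pi-\theta_0]$. For
\[
(\theta^0,\beta^0)\in\mathcal R:=\bigl[\tfrac32\theta_0,\ \pi-\tfrac32\theta_0\bigr]\times[-2,2],
\]
let $\Gamma^0$ be the normal graph of $\vp^0=\beta^0\delta K^{-1}\psi$ over
$\Sigma[r_0,z_0,\theta^0]$. Here $z_0=O(r_0/K)$ is chosen so that the flat end has
height zero. Then
\begin{equation}\label{eq:init}
Q(\vp^0)\le o(\eta^2),\qquad \pm\beta(0)>1\ \text{ if }\beta^0=\pm2 .
\end{equation}

We let $r(t),z(t),\theta(t)$ evolve so that the quantities
\begin{equation}\label{eq:mod}
\cM_{\nabla f}\qquad\text{and}\qquad
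\log\frac{V_1\,\omega_2(\theta)}{V_2\,\omega_1(\theta)}
\end{equation}
remain constant. Both are $O(1/K)$ at $t=0$. For the first this follows from the
invariance of $S_\theta$ and $\psi$ under $y\mapsto-y$, and for the second from
\eqref{eq:vol}. By the implicit function theorem and \eqref{eq:matrix}, the first
quantity determines $(r,z)$ locally. The second then determines $\theta$, because
$(\omega_1/\omega_2)'>0$.

Fix $M_0\ge8\pi C_0$ with $\|\vp^0\|\le M_0\eta$, and let $M=2M_0$. We call a time
$t_*$ \emph{admissible} if, on $[0,t_*]$, the solution is smooth, these parameters
exist, and $\Gamma(t)$ is the normal graph of a function $\vp$ over
$\Sigma[r,z,\theta]$ with
\begin{equation}\label{eq:hyp}
\|\vp\|<M\eta,\qquad|\vp|_2<\eps,\qquad\theta_0<\theta<\pi-\theta_0,\qquad
r<\sqrt{r_0},\qquad|z|<\eps .
\end{equation}
All statements in Sections~\ref{sec:stab} and~\ref{sec:shape} concern admissible
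times. By \eqref{eq:moment} and \eqref{eq:vol}, the conditions \eqref{eq:mod} give
$L_1\vp=o(\eta)$ and $L_2\vp=O(1/K)$. Hence
\begin{equation}\label{eq:coer}
\|\vp\|^2\le C_0Q(\vp)+M_0^2\beta^2\eta^2+o(\eta^2).
\end{equation}

\subsection{Estimates for the parameters}

A dot denotes the derivative in the physical time $t$. We also use the rescaled
time $\hat t$, defined by $\mathrm d\hat t=\mathrm dt/r$. Put
\[
W_i=r^3V_i,\qquad W=W_1+W_2,\qquad
\cD_0=\int_{Z_L}|\nabla u|^2,\qquad \cD=\int_{Z_{2\Lambda}}|\nabla u|^2 .
\]
In normalized coordinates and rescaled time, particles move with the velocity
$\tilde u=u-\dot ze_3-\dot rx$. In core coordinates they move with the velocity
$K\hat u$, where $\hat u=(\tilde u_{\rm rad},\tilde u_3,\tilde u_\vartheta/|x'|)$.
Consequently,
\begin{equation}\label{eq:transport}
\partial_{\hat t}\cM_G=K\int_{E_1}\nabla_{y,s}\cdot(G\hat u)\dd y\dd s,\qquad
\partial_{\hat t}\log W_i=\frac1{V_i}\int_{E_i}\tilde u\cdot\nabla\chi_i\dd x .
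\end{equation}

\begin{lemma}\label{lem:mod}
For each $R$ we have $\|\hat u\|_{H^1(\cY\cap\{|y|<R\})}\le C_R\sqrt{\cD_0}$.
Moreover,
\[
|\dot r|\le CK^{1/3}\sqrt{\cD_0},\qquad
|\partial_{\hat t}\log W_i|+|\partial_{\hat t}\theta|\le CK^{-1}\sqrt{\cD_0}.
\]
\end{lemma}
\begin{proof}
By symmetry, the horizontal velocity $u'$ has mean zero on $Z_L$. Hence
$\|u'\|_{L^6(Z_L)}\le C\sqrt{\cD_0}$. The Dirichlet integral over one period in
core coordinates is comparable to the Dirichlet integral over all $K$ periods in
normalized coordinates. Thus, on $\{|y|<R\}$, the field
$(u_{\rm rad},u_3,u_\vartheta/|x'|)$ differs from a constant $(q_1,q_2,0)$ by
$O(\sqrt{\cD_0})$ in $H^1$. The last entry is zero by reflection symmetry, and
H\"older's inequality gives $|q_1|\le CK^{1/3}\sqrt{\cD_0}$.

Take $G=\partial_jf$ in \eqref{eq:transport}. The left side vanishes, and
$\int_{E_1}\nabla^2f$ is close to the matrix \eqref{eq:matrix}. Therefore
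$(\dot r,\dot z)=(q_1,q_2)+O(\sqrt{\cD_0}+|\dot r|/K)$, which proves the first two
bounds. In particular $\|\tilde u\|_{L^2(\cT)}\le CK^{-1}\sqrt{\cD_0}$. Since
$\|\nabla\chi_i\|_{L^2(E_i)}\le C$, the bound on $W_i$ follows from
\eqref{eq:transport}, and the bound on $\theta$ from \eqref{eq:mod}.
\end{proof}

\subsection{Far-field estimates}

In this subsection lengths are physical, and cylinders are centred at $z(t)e_3$.
In $Z_3\setminus Z_{Lr}$ the interface is a graph $x_3=h(x',t)$. For
$Lr\le\varrho\le1$, let $\cH(\varrho,t)$ be the $C^{1,1/2}$ norm of $\nabla h$ on
$\varrho\le|x'|\le2\varrho$, with lengths measured in units of $\varrho$. Let
\[
\cU(\varrho,t)^2=\frac1\varrho\int_{Z_{2\varrho}\setminus Z_\varrho}|\nabla u|^2 .
\]
By \eqref{eq:hyp}, $\cH\le C\eps$. A subscript $j$ denotes the value at
$\varrho_j=2^jLr$, for $j\ge0$ with $\varrho_j\le1$.

\begin{lemma}\label{lem:ell}
At each time,
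\begin{equation}\label{eq:ell}
\cU_k\le C2^{-\frac{31}{16}k}\log K+C\sum_{j\le k}2^{-\frac{31}{16}(k-j)}\cH_j
+C\sum_{j>k}2^{-\frac{15}{16}(j-k)}\cH_j+C\varrho_k^{15/16}.
\end{equation}
Also $\cD_0\le C\log^2K$ and $\|\nabla u\|_{L^2(\Omega)}\le C$.
\end{lemma}
\begin{proof}
\emph{Step 1: homogeneous solutions.} If $v$ solves the Stokes system with
viscosity $\nu$ and without force in $Z_\varrho$, then
\begin{equation}\label{eq:decay}
\|\nabla v\|_{L^2(Z_{\varrho'})}\le C(\varrho'/\varrho)^{23/16}\|\nabla v\|_{L^2(Z_\varrho)}
\qquad(r\le\varrho'\le\varrho\le1).
\end{equation}
For a flat interface, $\nabla v$ is locally bounded, so this holds with the
exponent $3/2$. Our $\nu$ differs from the flat one on a fraction
$O(\eps+r/\varrho)$ of $Z_\varrho$. As this fraction tends to zero, solutions
bounded in $H^1$ converge locally in $H^1$ to flat solutions, along subsequences.
Thus, when the fraction is small, \eqref{eq:decay} holds with $C=1$ for one small
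fixed ratio $\varrho'/\varrho$. Iteration proves \eqref{eq:decay}.

Suppose now that $v$ is the solution in $\Omega$ with a force $\mathsf f$
satisfying $|\langle\mathsf f,w\rangle|\le N\|\nabla w\|_{L^2(Z_{\varrho'})}$.
Test with the solution $w$ whose force is $\nabla\cdot G$, where $G\in L^2$
vanishes on $Z_\varrho$, and apply \eqref{eq:decay} to $w$. This gives
\begin{equation}\label{eq:decay-dual}
\|\nabla v\|_{L^2(\Omega\setminus Z_\varrho)}\le C(\varrho'/\varrho)^{23/16}N .
\end{equation}

\emph{Step 2: decomposition of the force.} Let $\zeta^j$ be the analogue of
$\zeta$ at the radius $\varrho_j$, let $\zeta^{-1}=0$, and let $w_j$ be the mean
of a test field $w$ over $Z_{2\varrho_j}\setminus Z_{\varrho_j}$. Summation by
parts writes $\int_\Gamma Hn\cdot w$ as
\[
\sum_j\int_\Gamma(\zeta^j-\zeta^{j-1})Hn\cdot(w-w_j)
+\sum_j\Bigl(\int_\Gamma\zeta^jHn\Bigr)\cdot(w_j-w_{j+1}),
\]
plus a bounded functional supported outside a fixed cylinder. The vector
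$\int_\Gamma\zeta^jHn=\int_\Gamma\nabla_\Gamma\zeta^j$ is $O(\varrho_j\cH_j)$.
Therefore every term except the first one is bounded by
$C\varrho_j^{1/2}(\cH_{j-1}+\cH_j)$, with $\cH_{-1}=0$, times the $L^2$ norm of
$\nabla w$ on the neighbouring shells.

For the first term we use normalized units, in which $|H|\le C+C\eps/\rho$. The
means of $|w-w_0|$ over successive dyadic tubes around $\mathbb S^1$ differ by at
most $C\|\nabla w\|_{L^2}$. By the trace inequality on balls of radius $d$,
\[
\int_{\Gamma\cap\{d\le\rho\le2d\}}\rho^{-1}|w-w_0|\le C\log K\,\|\nabla w\|_{L^2(Z_{2L})}
\qquad(K^{-1}\le d\le1).
\]
There are $O(\log K)$ dyadic values of $d$, and $\eps\log K=1$. So the first term
has norm at most $Cr^{1/2}\log K$ in physical units.

Solve the Stokes system for each term separately. Apply \eqref{eq:decay} at
smaller scales and \eqref{eq:decay-dual} at larger ones, and sum. This gives all
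three assertions.
\end{proof}

\begin{lemma}\label{lem:far}
For $Lr(t)\le\varrho\le1/4$ we have $\cH+\cU\le C\Phi$, where
\[
\Phi(\varrho,t)=\Bigl(\frac{r(t)}\varrho+\frac1\Lambda\Bigr)^{15/8}\log K+\varrho^{1/2}.
\]
In particular, at $\varrho=\Lambda r$ we have $\cH+\cU\le C\eps_\Lambda$, with
$\eps_\Lambda:=K^{-3/2}\log K$.
\end{lemma}
\begin{proof}
Let $N$ be the supremum of $\cH/\Phi$ over these radii and all admissible times.
It is finite, and \eqref{eq:ell} gives $\cU\le C(1+N)\Phi$. Suppose that
$N\to\infty$ along a sequence with $K\to\infty$. Choose $(\varrho_K,t_K)$ with
\[
\lambda:=\cH(\varrho_K,t_K)\ge\tfrac12N\Phi(\varrho_K,t_K).
\]
Since $\lambda\le C\eps$, both $\varrho_K$ and $q:=r(t_K)/\varrho_K+1/\Lambda$ tend
to zero.

Rescale space and time by $\varrho_K$, and shift $t_K$ to $0$. By
Lemmas~\ref{lem:mod} and~\ref{lem:ell}, the quantity $W^{1/3}$, which is comparable
to $r$, changes at a speed of at most $CK^{-1}\log K\le1/\Lambda$. Hence, in the
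new units, $r(t)\le C(1+|t|)q$ for $t\le0$, and
\begin{equation}\label{eq:blow}
(\cH+\cU)(\varrho,t)\le C\lambda(1+|t|)^2\bigl(\varrho^{-15/8}+\varrho^{1/2}\bigr).
\end{equation}
At $\varrho=Lr(t)$ the right side also bounds $\sqrt{\cD_0}$, because
$\lambda\ge q^{15/8}\log K$. On bounded time intervals we have $r^2=o(\lambda)$.

Use a vertically moving frame in which $h$ has mean zero on $1\le|x'|\le2$. The
equation $\partial_th=u_3-u'\cdot\nabla h$ and symmetry then bound the mean of $u$
on the unit shell by $C\lambda(1+|t|)^2$. So $u/\lambda$ is bounded in
$W^{1,p}_{\rm loc}(\R^3)$ for $1<p<24/23$, locally uniformly in time. By Schauder
estimates, $h/\lambda$ is locally equi-Lipschitz in space and time away from
$x'=0$. Let $u_\infty$ and $h_\infty$ be limits along a subsequence.

We pass to the limit in \eqref{eq:weak}, for a smooth compactly supported
divergence-free field $v$. Write $\bar v(x')=v(x',h(x'))$. The part of $\Gamma$ in
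$Z_{Lr}$ has area $O(r^2)$, so
\[
\int_\Gamma\nabla_\Gamma\cdot v=\int_{|x'|>Lr}
\bigl(\nabla\cdot\bar v'+\nabla h\cdot\nabla\bar v_3+O(|\nabla h|^2)\bigr)\dd x'+O(r^2).
\]
The first term integrates to $O(r^2)$. The third contributes $O(\eps\lambda)$,
because $\varrho^{-15/8}$ is locally integrable in the plane. With the flat
viscosity we obtain
\[
\int_{\R^3}2\nu\,\D u_\infty:\D v=-\int_{\R^2}\nabla h_\infty\cdot\nabla v_3(\cdot,0),
\qquad\partial_th_\infty=u_{\infty,3}(\cdot,0).
\]
All functions here are locally integrable and grow at most polynomially.

Let $\hat G\in C_c^\infty(\R^2\setminus\{0\})$. By approximation we may take
$v=w[|\nabla|^{-1}G]$, and \eqref{eq:flat} yields
$\frac{\mathrm d}{\mathrm dt}\int h_\infty G=-c_*\int h_\infty|\nabla|G$. Therefore
\[
\int h_\infty(0)\,G=\int h_\infty(t)\,e^{c_*t|\nabla|}G\qquad(t\le0).
\]
If the rescaled initial times stay bounded, the right side vanishes at their
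limit, since $h$ is initially constant. Otherwise it tends to zero as
$t\to-\infty$, by \eqref{eq:blow}. Thus $h_\infty(0)$ is a polynomial. It is affine
by \eqref{eq:blow} and constant by symmetry.

Lemma~\ref{lem:smooth} bounds $h(0)/\lambda$ in $C^{3,1/2}$ on the unit annulus.
Hence $\cH(1,0)/\lambda\to0$, although this ratio equals $1$. So $N$ is bounded.
\end{proof}

\subsection{Pressure estimates}

We return to normalized coordinates.

\begin{lemma}\label{lem:pressure}
We have $\cD\ge cK^{-2}$. At each time there are constants $P_1,P_2$ such that,
for a suitable normalization of $p$,
\begin{equation}\label{eq:p}
\|p-P_i\chi_i\|_{L^2(E_i\cap Z_{2\Lambda})}+K^{-1}|P_i|\le C\sqrt\cD,\qquad
|P_i-\kappa|\le C(\eta+\sqrt\cD).
\end{equation}
Consequently, for $v\in H_0^1(Z_{2\Lambda})^3$,
\begin{equation}\label{eq:balance}
\Bigl|\int_\Gamma\nabla_\Gamma\cdot v-\sum_iP_i\int_{E_i}\chi_i\,\nabla\cdot v\Bigr|
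\le C\sqrt\cD\,\|\nabla v\|_{L^2}.
\end{equation}
\end{lemma}
\begin{proof}
On a bounded John domain $O$ one has
$\|p-p_O\|_{L^2(O)}\le C\|\nabla p\|_{H^{-1}(O)}$. Here $p_O$ is the mean, the dual
norm refers to $\|\nabla v\|_{L^2}$, and $C$ depends only on the John constant
\cite{ADM,DRS}. Normalize $p$ to have mean zero on
$Z_{2\Lambda}\setminus Z_\Lambda$. By \eqref{eq:weak} and Lemma~\ref{lem:far},
\begin{equation}\label{eq:shell}
\|p\|_{L^2(Z_{2\Lambda}\setminus Z_\Lambda)}+\|\nabla u\|_{L^2(Z_{2\Lambda}\setminus Z_\Lambda)}
\le C\Lambda^{1/2}\eps_\Lambda=o(K^{-1}).
\end{equation}

Fix $C_1$ so large that the surfaces $Kl_i=\pm C_1$ meet $\Gamma$ only on the
wings, and transversally. The sets
\[
E_i\cap\{Kl_i>-C_1\}\qquad\text{and}\qquad E_i\cap Z_{2\Lambda}\cap\{Kl_i<C_1\}
\]
are John domains with constants independent of $K$. To see this, start from a
point in the core. Since $\cY_i$ is connected, one reaches the middle of the
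relevant wedge through the nearest hole, in a geometry that is uniform at the
scale $1/K$. One then follows the middle of the wedge, where the distance to the
boundary is comparable to $\rho$, and continues to the centre of the chamber or of
the exterior half-cylinder. A point outside the core joins such a path at its own
scale.

Inside each phase $\nabla p=\nu_i\Delta u$. So on each of the two sets, $p$ is
within $C\sqrt\cD$ of a constant in $L^2$. Let $P_i$ be the constant for the first
set. By \eqref{eq:shell}, the constant for the second may be replaced by zero, at
the price of an additional error $o(K^{-1})$. The intersection of the two sets has
volume comparable to $K^{-2}$. This proves the first part of \eqref{eq:p}, and
\eqref{eq:balance}, with $\sqrt\cD+o(K^{-1})$ in place of $\sqrt\cD$.

Now test with a smooth field supported in a ball of fixed size around the pole of
the $i$th cap, and with unit flux through that cap. Replacing $\Gamma$ by
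$\Sigma_\theta$ changes the surface integrals by $O(\eta)$. Thus
$|P_i-\kappa|\le C(\eta+\sqrt\cD)$. Together with
$K^{-1}|P_i|\le C\sqrt\cD+o(K^{-1})$, this forces $\cD\ge cK^{-2}$. The terms
$o(K^{-1})$ can then be dropped.
\end{proof}

\begin{lemma}\label{lem:loj}
{\rm(i)} At each time,
$|Q(\vp)|\le C\eta\sqrt{\Lambda\,\cD\log K}+o(\eta^2)$.

{\rm(ii)} Along any sequence of times with $\cD=o(\delta^2)$, we have $\beta\to0$.
\end{lemma}
\begin{proof}
(i) Extend the field $\zeta\vp\,n_{\Sigma_\theta}$ constantly along the normals of
$\Sigma_\theta$, and cut it off at a distance $c\rho$. Call the result $v$. On the
flat end, the mean square of $\vp$ over a dyadic annulus in $Z_{2\Lambda}$ is at
most $C\eta^2\log K$. On the outermost annulus we have used
$\Lambda\eps_\Lambda\log K=o(\eta)$ here. Hence
\[
\|\nabla v\|_{L^2}^2\le C\int_{\Sigma_\theta\cap Z_{2\Lambda}}
\bigl(\rho|\nabla\vp|^2+\rho^{-1}\vp^2\bigr)\le C\eta^2\Lambda\log K .
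\]
Put $w_i=\int_{E_i}\chi_i\nabla\cdot v$. With $e$ as in Lemma~\ref{lem:exp},
\[
e'(1)=\int_\Gamma\nabla_\Gamma\cdot v-\int_\Gamma\vp\,e_3\cdot\nabla_\Gamma\zeta
-I'(V)\sum_i\Bigl(w_i+\int_{E_i}v\cdot\nabla\chi_i\Bigr).
\]
The second term is $O(\Lambda\eps_\Lambda\eta\sqrt{\log K})=o(\eta^2)$, and
$\int_{E_i}v\cdot\nabla\chi_i=O(K^{-2})$. So Lemma~\ref{lem:exp} and
\eqref{eq:balance} give
\begin{equation}\label{eq:Q1}
Q(\vp)=\sum_i\bigl(P_i-I'(V)\bigr)w_i+O\bigl(\eta\sqrt{\Lambda\,\cD\log K}\bigr)+o(\eta^2).
\end{equation}
By \eqref{eq:vol}, $w_i=V_i-\omega_i+O(K^{-1})$. The choice of $\theta$ in
\eqref{eq:mod} then shows that $w_i=qV_i+O(K^{-1})$, with the same number
$q=O(\eta)$ for both chambers.

Next, test \eqref{eq:balance} with the dilation field $x$, cut off between $Z_L$
and $Z_{2L}$. For this field, the first variation of the plane vanishes and the
errors on the flat end are quadratic. So the first variation of $\Gamma$ is
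$2\cA+O(\eta^2)$, which equals $3VI'(V)+O(K^{-1}\log K)$ by \eqref{eq:exp}. Thus
\[
\Bigl|\sum_i\bigl(P_i-I'(V)\bigr)V_i\Bigr|\le C\sqrt\cD+CK^{-1}\log K .
\]
Since also $|P_i-I'(V)|\le C(\eta+\sqrt\cD)$, the sum in \eqref{eq:Q1} is
$O(\eta\sqrt\cD)+o(\eta^2)$.

(ii) For $G\in C_c^\infty(\cY)$, extend $G\,n_{\Sigma_\theta}$ in the same way.
Then $\|\nabla v\|_{L^2}\le C$ and $\|\nabla v\|_{L^1}\le C/K$, so
$\int_\Gamma\nabla_\Gamma\cdot v=O(\sqrt\cD)=o(\delta)$ by
Lemma~\ref{lem:pressure}. Expansion of the area element shows that the same
integral equals
\[
O(K^{-1})+\delta\Bigl(\int_{S_\theta}\bigl(\nabla\hat\vp\cdot\nabla G-|A|^2\hat\vp\,G\bigr)+o(1)\Bigr).
\]
Every core limit is therefore a Jacobi field. Apply Lemma~\ref{lem:scherk} and
\eqref{eq:beta}.
\end{proof}

\subsection{Main energy estimates}

\begin{lemma}\label{lem:energy}
We have
\begin{equation}\label{eq:energy}
\frac{\mathrm d}{\mathrm dt}(r^2\cA)\le-cr\cD,\qquad
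\frac{\mathrm d}{\mathrm dt}(r^2\cE)\le-cr\cD+CrK^{-2}.
\end{equation}
For admissible times $t_1\le t_2$ it follows that
\begin{equation}\label{eq:life}
r(t_2)+K^{-2}(t_2-t_1)\le Cr(t_1).
\end{equation}
\end{lemma}
\begin{proof}
Let $u^\circ$ be $u$ minus its mean over $Z_{2\Lambda}\setminus Z_\Lambda$. This
mean is vertical, and near $\Gamma$ the cutoff does not depend on $x_3$. The
transport theorem and \eqref{eq:weak} with $v=\zeta u^\circ$ give
\[
\frac1r\frac{\mathrm d}{\mathrm dt}(r^2\cA)
=-\int2\nu\zeta|\D u|^2-\int\sigma u^\circ\cdot\nabla\zeta
+\int_\Gamma(u^\circ\cdot n)\,\partial_n\zeta+O\bigl(|\dot r|\Lambda^2\eps_\Lambda^2\bigr).
\]
The last term comes from the motion of the cutoff. It is quadratic in the slope
because the area of the plane has been subtracted. By Lemma~\ref{lem:mod} it is
$O(K^{-16/15}\log^2K)\sqrt\cD$.

By Lemma~\ref{lem:far} and \eqref{eq:shell}, the second and third terms are
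$O(\Lambda\eps_\Lambda^2)=o(K^{-2})$. The mean rotation of $u$ on $Z_\Lambda$
vanishes by symmetry, so Korn's inequality bounds the first term by
$-c\cD+o(K^{-2})$. Since $\cD\ge cK^{-2}$, all errors are absorbed. This is the
first inequality.

The second follows from Young's inequality, because $r^2I(V)=I(W)$ and, by
Lemma~\ref{lem:mod},
\begin{equation}\label{eq:IW}
\Bigl|\frac{\mathrm d}{\mathrm dt}I(W)\Bigr|\le CrK^{-1}\sqrt\cD .
\end{equation}
Finally, $\cA$ is comparable to $1$ and
$\frac{\mathrm d}{\mathrm dt}(r\sqrt\cA)\le-cK^{-2}$. This gives \eqref{eq:life}.
\end{proof}

We write $Q(t)=Q(\vp(t))$. The \emph{rescaled length} of a time interval is its
length in $\hat t$.

\begin{lemma}\label{lem:Q}
If $[t_1,t_2]$ has rescaled length at most $\tau$, then
\begin{equation}\label{eq:window}
Q(t_2)+c\int_{t_1}^{t_2}\cD\dd\hat t\le Q(t_1)+o(\eta^2).
\end{equation}
Every interval of rescaled length $\tau/2$ contains a time at which
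$Q=o(\eta^2)$. At all times,
\begin{equation}\label{eq:cone}
Q(t)\le o(\eta^2),\qquad\|\vp\|\le M_0|\beta|\eta+o(\eta).
\end{equation}
\end{lemma}
\begin{proof}
By Lemmas~\ref{lem:mod} and~\ref{lem:ell}, both $\log W$ and $\theta$ vary by
$O(K^{-3/20}\log K)$ on $[t_1,t_2]$. So does $\log r$, since
$W=r^3(\omega(\theta)+O(\eta))$. By \eqref{eq:cons}, the quantity $r^2\cE_\theta$
varies by at most $Cr^2K^{-23/20}\log^2K$, which is $r^2o(\eta^2)$. Also
$\tau K^{-2}=o(\eta^2)$. Integrating the second inequality in \eqref{eq:energy} and
using \eqref{eq:exp}, we obtain \eqref{eq:window}.

Since $|Q|\le C\eta^2$, an interval of rescaled length $\tau/2$ contains a time
with $\cD\le C\eta^2/\tau$. At that time $Q=o(\eta^2)$ by Lemma~\ref{lem:loj}(i),
because $\Lambda\log K=o(\tau)$. To bound $Q(t)$, apply \eqref{eq:window} starting
from such a time if $\hat t\ge\tau$, and from $t=0$ otherwise, using
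\eqref{eq:init}. The second part of \eqref{eq:cone} then follows from
\eqref{eq:coer}.
\end{proof}

\subsection{The two unstable parameters}

\begin{lemma}\label{lem:sign}
Let $K$ be large. If $|\beta(t_1)|\ge1$, then $\beta$ does not vanish at any later
admissible time.
\end{lemma}
\begin{proof}
Suppose that $\beta(t_2)=0$ for some $t_2>t_1$, along a sequence with $K\to\infty$.
If $[t_1,t_2]$ has rescaled length at most $\tau$, put $t_3=t_2$. Then
$Q(t_3)\ge-o(\eta^2)$ by \eqref{eq:coer}. Otherwise, Lemma~\ref{lem:Q} provides a
time $t_3$ with the same property at a rescaled distance between $\tau/2$ and
$\tau$ after $t_1$. In both cases, \eqref{eq:window} and \eqref{eq:cone} give
\[
\int_{t_1}^{t_3}\cD\dd\hat t=o(\eta^2).
\]
Let $\mathcal I$ be the part of $[t_1,t_3]$ within rescaled distance $1/K$ of
$t_1$. By \eqref{eq:transport} and Lemma~\ref{lem:mod}, each moment $\cM_G$ varies
on $\mathcal I$ by at most
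\[
C_GK\int_{\mathcal I}\sqrt\cD\dd\hat t=o(\eta\sqrt K)=o(\delta).
\]
The angle also varies by $o(\delta)$, and hence so does $\cM_G(\Sigma_\theta)$. By
\eqref{eq:moment}, the core limit is the same for every choice of times in
$\mathcal I$. Thus $|\beta|\ge1-o(1)$ throughout $\mathcal I$, by \eqref{eq:beta}.

In particular $t_2\notin\mathcal I$, so $\mathcal I$ has rescaled length $1/K$. It
therefore contains a time with $\cD=o(K\eta^2)=o(\delta^2)$. This contradicts
Lemma~\ref{lem:loj}(ii).
\end{proof}

\begin{lemma}\label{lem:angle}
On an interval of rescaled length at most $K^{3/2}$, the angle varies by $o(1)$. If
the rescaled length equals $K^{3/2}$ and $\theta\to\theta_\infty$ along a sequence,
then the increment of $\log W_i$ over the interval is
\begin{equation}\label{eq:drain}
-K^{-1/2}\Bigl(\frac{\kappa\,\cC_i}{\omega_i}(\theta_\infty)+o(1)\Bigr).
\end{equation}
Consequently, for large $K$, once $\theta<2\theta_0$ the angle stays below
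$3\theta_0$, and once $\theta>\pi-2\theta_0$ it stays above $\pi-3\theta_0$.
\end{lemma}
\begin{proof}
Let $r_1$ be the radius at the start of the interval. By \eqref{eq:energy},
\eqref{eq:life} and \eqref{eq:exp},
\[
\int r^2\cD\dd\hat t\le Cr_1^2\bigl(K^{-1}\log K+K^{-1/2}\bigr).
\]
Lemma~\ref{lem:mod} and the Cauchy--Schwarz inequality show that $W_i$ varies by at
most $Cr_1^3K^{-1/2}$. Hence $\theta$ and $\log r$ vary by $o(1)$. On an interval of
full length, the mean of $\cD$ is therefore at most $CK^{-2}$.

Work in core coordinates. The interface converges to $S_{\theta_\infty}$ locally in
$C^2$, uniformly in time. By Lemmas~\ref{lem:mod} and~\ref{lem:pressure}, the fields
$K\hat u$ and $p$ are bounded in $H^1_{\rm loc}$ and $L^2_{\rm loc}$, in mean square
over time, and $P_i\to\kappa$ in mean square. In the same sense, the normalized
strain $\D u$ differs from $\D_{y,s}(K\hat u)$ by $o(1)$ in $L^2_{\rm loc}$, because
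$\dot r$ and $\hat u$ tend to zero. So the time averages converge weakly, along a
subsequence, to a pair $(U,\Pi)$ with
\[
\nabla U\in L^2(\cY),\qquad\nabla\cdot U=0,\qquad\Pi-\kappa\chi_i\in L^2(\cY_i).
\]
Here $\chi_i$ also denotes its limit in core coordinates.

Average the first identity in \eqref{eq:transport}. Since $\cM_G$ is bounded, we get
$\int_{\cY_1}\nabla\cdot(GU)=0$ for every $G$. Thus $U$ is tangent to
$S_{\theta_\infty}$, and $U\in\cV_{\theta_\infty}$.

A smooth compactly supported field tangent to $S_{\theta_\infty}$ is a $C^1$ limit,
uniformly in time, of fields tangent to $\Gamma(t)$: one subtracts the normal
component. For such fields the right side of \eqref{eq:weak} vanishes. Hence
$\int(2\nu\D U-\Pi I):\nabla v=0$ for all compactly supported tangent fields $v$, and
by density these may be taken in $H^1$.

Take $v=\zeta_0(|y|/R)\Psi$ with $\Psi\in\cV_{\theta_\infty}$, and let $R\to\infty$.
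By \eqref{eq:cell-poinc}, the only term involving the gradient of the cutoff that
survives is the one containing $\kappa\chi_i$. Therefore
\[
\mathsf a(U,\Psi)=-\kappa\sum_i\int_{\cY_i}\Psi\cdot\nabla\chi_i
=\kappa\bigl(J_1(\Psi)+J_2(\Psi)\bigr),
\]
and Lemma~\ref{lem:cond}(i) gives $J_i(U)=\kappa\,\cC_i$. By the second identity in
\eqref{eq:transport}, the mean of $K^2\partial_{\hat t}\log W_i$ converges to
$-J_i(U)/\omega_i$. This is \eqref{eq:drain}.

By \eqref{eq:mod}, $\theta$ is an increasing function of $W_1/W_2$. So, for large
$K$, Lemma~\ref{lem:cond}(ii) shows that $\theta$ decreases over every interval of
full length that begins with $\theta\le2\theta_0$. Divide the later times into such
intervals and one shorter remainder. Since $\theta$ varies by $o(1)$ on each, it
stays below $3\theta_0$. The argument at the other end is the same.
\end{proof}

\section{Shape regularity analysis}\label{sec:shape}

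We now recover the pointwise part of \eqref{eq:hyp} with room to spare.

\begin{lemma}\label{lem:shape}
There is $c>0$ such that
\[
|\vp|_2\le K^{-c},\qquad |z|\le Cr_0^{1/3},\qquad
|\vp|_k\le C_k(\log K)^{C_k}\quad(k\ge3).
\]
\end{lemma}
\begin{proof}
\emph{Step 1: higher derivatives.} A ball $B$ of radius $c_0\rho$ near $\mathbb S^1$
has at least $c/\rho$ disjoint images under the symmetry group. Together with
Lemma~\ref{lem:ell}, this gives $\rho^{-1}\int_B|\nabla u|^2\le C\log^2K$ at all
scales. The Schauder estimates recalled in Appendix~\ref{app:smooth} then give
\begin{equation}\label{eq:gradu}
|\nabla u|\le C\rho^{-1}\log K
\end{equation}
away from $\partial\Omega$.

Follow a fluid particle on $\Gamma$, and let $d=r\rho$ be its physical length scale.
If $\rho\le2L$, then \eqref{eq:gradu} and Lemma~\ref{lem:mod} bound its speed relative
to the core circle by $C\log^2K$. On the flat end, $d$ is comparable to the distance
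from the axis, and the horizontal speed is at most $C\log K$ by symmetry. On the rest
of $\Gamma$, $d$ is comparable to $1$ and the speed is at most $C\log K$. In each case,
$d$ changes by at most a bounded factor during the time $d/\log^3K$.

Rescale by $d/\log^3K$ in the frame of the particle. By \eqref{eq:hyp} and
\eqref{eq:gradu}, the interface stays a graph over a fixed plane, and
Lemma~\ref{lem:smooth} applies with $\lambda=C/\log^2K$. For times near $0$ we use its
second alternative. Repeated application gives the bounds on $|\vp|_k$.

\emph{Step 2: smallness.} We claim that the mean square of $\vp/\rho$ on every ball of
radius $c_0\rho$ is at most $K^{-c}$. For $\rho\le L$, symmetry and $\|\vp\|\le M\eta$
bound it by $C\eta^2/\rho\le C\delta^2$. For $L\le\rho\le\Lambda$ it is at most
$C\eta^2\log K$. For $\Lambda r\le d\le r_0^{1/4}$, the claim follows by integrating
the slope bound of Lemma~\ref{lem:far} outwards.

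For the remaining scales we use physical units. By \eqref{eq:life}, $t\le CK^2r_0$ and
$r\le Cr_0$. On the part of $\Gamma$ outside the thin cylinder
$\{|x'|<r_0^{1/3}/2,\ |x_3|<1\}$, the bound $\|u\|_{L^6}\le C$ and \eqref{eq:gradu} give
$|u|\le Cr_0^{-1/6}$. Particles there move by less than $r_0^{1/2}$. At
$|x'|=r_0^{1/3}$, the height of $\Gamma$ is therefore $O(r_0^{1/2})$. By \eqref{eq:hyp}
it is also $z+O(r_0^{1/3})$. Thus $|z|\le Cr_0^{1/3}$, and it follows that
$|\vp|/\rho\le Cr_0^{1/12}$ where $d\ge r_0^{1/4}$.

This proves the claim. Interpolation with the bound on $|\vp|_3$ gives
$|\vp|_2\le K^{-c}$, with a smaller $c$.
\end{proof}

\section{Formation of the singularity}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix a large $K$ and $r_0\le e^{-K}$. Define four subsets $B_\pm$, $O_\pm$ of the
rectangle $\mathcal R$ by requiring that, at some admissible time,
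\[
B_\pm:\ \pm\beta>1,\qquad O_-:\ \theta<2\theta_0,\qquad O_+:\ \theta>\pi-2\theta_0 .
\]
They are relatively open, by continuous dependence and the implicit function theorem
for \eqref{eq:mod}. By \eqref{eq:init} and the definition of $\mathcal R$, each contains
the corresponding side of the rectangle. Lemma~\ref{lem:sign} gives
$B_+\cap B_-=\emptyset$, and Lemma~\ref{lem:angle} gives $O_+\cap O_-=\emptyset$.

The Poincar\'e--Miranda theorem provides a common zero of the two functions
\[
\dist(\cdot,\mathcal R\setminus O_+)-\dist(\cdot,\mathcal R\setminus O_-),\qquad
\dist(\cdot,\mathcal R\setminus B_+)-\dist(\cdot,\mathcal R\setminus B_-).
\]
By disjointness, this point lies in none of the four sets. Take the corresponding
surface $\Gamma^0$, and let $T$ be the supremum of its admissible times.

On $[0,T)$ we have $|\beta|\le1$ and $2\theta_0\le\theta\le\pi-2\theta_0$. By
\eqref{eq:cone}, $\|\vp\|\le\frac34M\eta$. By \eqref{eq:life}, $r\le Cr_0$ and
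$T\le CK^2r_0$. Together with Lemma~\ref{lem:shape}, this shows that every inequality in
\eqref{eq:hyp} holds with a margin that is uniform in time.

If $r$ were bounded below, the interfaces would be uniformly smooth and uniformly
embedded. The solution and its parameters would then continue admissibly beyond $T$,
which is impossible. So $\inf r=0$, and \eqref{eq:life} gives $r(t)\to0$ and
$T-t\le CK^2r(t)$.

For the reverse bound, integrate \eqref{eq:IW} and use \eqref{eq:energy} and
\eqref{eq:life}:
\[
c\,r(t)^2\le I(W(t))\le\frac CK\Bigl(\int_t^Tr\cD\dd t'\Bigr)^{1/2}\Bigl(\int_t^Tr\dd t'\Bigr)^{1/2}
\le\frac CK\,r(t)^{3/2}(T-t)^{1/2}.
\]
Thus $K^2r(t)\le C(T-t)$. This proves (ii) and justifies the rate \eqref{eq:heur}. Since
the core is $C^2$-close to a Scherk tower of period $2\pi r/K$, the maximal curvature is
comparable to $K/r$. This proves (i), and it shows that $T$ is the lifespan of the smooth
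solution.

By \eqref{eq:gradu} and Lemma~\ref{lem:mod}, $|\dot z|\le C_K(1+|\log r|)$. This is
integrable up to $T$, so $z(t)e_3$ converges to a point $x_*$. Away from $x_*$, the
velocity is bounded and Lemma~\ref{lem:shape} bounds all derivatives of the interface.
Hence $\Gamma(t)$ converges smoothly there. The cylinder $z(t)e_3+Z_{Lr(t)}$ contains all
the handles and shrinks to $x_*$. The limit surface is therefore a Lipschitz graph of small
slope over a translate of $\Gamma_*$. This proves (iii).
\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:smooth}}\label{app:smooth}

Flatten the interface by $x_3\mapsto x_3-h(x',t)$. The result is a transmission problem in
divergence form, whose coefficients differ from the flat ones by $O(\lambda)$ in
$C^{k-1,1/2}$. Its force is $\Delta h\,e_3$ on $\{x_3=0\}$, up to quadratic terms.

We use the local Schauder estimates for this problem (see \cite{ADN,Si}). For
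$1\le j\le k$, on a smaller cylinder and on each side of the interface,
\[
\|u\|_{C^{j,1/2}}+\|p-\bar p\|_{C^{j-1,1/2}}\le C\bigl(\|h\|_{C^{j+1,1/2}}+\|u\|_{H^1}\bigr),
\]
where $\bar p$ is the mean pressure. Put $N=\lambda+\sup_t\|h(t)\|_{C^{k+1,1/2}}$. The right
side is at most $C\lambda$ for $j=k-1$, and at most $CN$ for $j=k$.

Let $\zeta_1(x')$ be a cutoff equal to $1$ for $|x'|\le7/4$. Subtract from $u$ the flat flow
$w[-c_*|\nabla|(\zeta_1h)]$. By \eqref{eq:flat}, the difference solves the flat problem in
$Z_{7/4}$ with data of size $C\lambda N$ in $C^{k-1,1/2}$. Its $H^1$ norm is at most
$C\lambda$. Also $\|u'\cdot\nabla h\|_{C^{k,1/2}}\le C\lambda N$. Hence
\[
\bigl\|\partial_th+c_*|\nabla|(\zeta_1h)\bigr\|_{C^{k,1/2}(|x'|<3/2)}\le C\lambda N+C\lambda .
\]

Multiply by a cutoff $\zeta_2$ supported in $|x'|<3/2$. If $t_0=-1$, let it also vanish near
the initial time. The commutator $[|\nabla|,\zeta_2]$ has order zero and contributes
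$O(\lambda)$. On frequencies of size $2^j$, the semigroup $e^{-c_*t|\nabla|}$ has norm at most
$Ce^{-c2^jt}$ in $L^\infty$. So Duhamel's formula gains one derivative in the H\"older scale,
uniformly in time. On a smaller space-time cylinder we obtain
\[
\sup_t\|h(t)\|_{C^{k+1,1/2}}\le C\lambda N+C\lambda .
\]

The hypotheses persist, with $C\lambda$ in place of $\lambda$, when any interior subcylinder
is rescaled to unit size. So the last estimate holds on all of them. Weight the top seminorm
by the power $k+\frac12$ of the distance to the lateral boundary, and also to the initial time
if $t_0=-1$, and take the supremum. For small $\lambda_0$ the term $C\lambda N$ is absorbed, as
in \cite{Si}. \qed

\section{Proof of Lemma~\ref{lem:cond}}\label{app:cond}

(i) The reflection $\xi_1\mapsto-\xi_1$ acts on $\cV_\theta$ and preserves $\mathsf a$,
because it preserves both phases. It changes the sign of $J_1$ and fixes $J_2$. The Riesz
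representatives $\Psi_1,\Psi_2$ of $J_1,J_2$ are therefore orthogonal. Since
$U=\kappa(\Psi_1+\Psi_2)$ and $J_i(\Psi_i)=\cC_i$, the assertion follows.

(ii) Let $\theta$ be small and put $d=\sin\frac\theta2$. The constants below do not depend on
$\theta$. Consider the fixed region
\[
O=\{|\xi_2|<1+|\xi_1|\}\cap\{\cos s<0\ \text{ or }\ |\xi_1|>2\}.
\]
It supports a divergence-free field $\Psi^0$, equivariant in $s$, with unit flux and
$\nabla\Psi^0\in L^2$. For $|\xi_1|\ge3$, take the planar flow whose stream function is a
smooth step function of $\xi_2/|\xi_1|$. Then join the two ends through the channel
$\{\cos s<0\}$.

By \eqref{eq:F}, at the point $(\xi_1,d\xi_2,s)$ with $(\xi_1,\xi_2,s)\in O$ we have
\[
F_\theta\ge(1-4d^2)\cosh\xi_1-\cos s>0 .
\]
Hence the field
$(d^{-1}\Psi^0_{\xi_1},\Psi^0_{\xi_2},d^{-1}\Psi^0_s)(\xi_1,\xi_2/d,s)$ is supported in
$\cY_1$. It is divergence-free, it has unit flux, and its Dirichlet integral is at most
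$Cd^{-3}$. Thus $\cC_1\ge c\theta^3$.

Next consider $\Psi_2$ on the box $B=\{|\xi_1|,|\xi_2|<5\}$. Its $\xi_1$- and $s$-components
are odd in $\xi_1$ and $s$, respectively, so they have mean zero on $B$. Over $3<\xi_1<4$, the
surface $S_\theta$ contains a graph $\xi_2=g(\xi_1,s)$ whose height and slope tend to zero
with $\theta$. Tangency along this graph controls the mean of the remaining component. So
$\|\Psi_2\|_{H^1(B)}\le C\|\nabla\Psi_2\|_{L^2}$. The cross-section $\cY_2\cap\{\xi_2=0\}$
lies in $|\xi_1|<1$, and the trace inequality gives $\cC_2\le C$.

Since $\omega_1$ is comparable to $\theta$ and $\omega_2$ to $\theta^{-3}$, we conclude that
\[
\frac{\cC_1}{\omega_1}-\frac{\cC_2}{\omega_2}\ge c\theta^2-C\theta^3>0
\]
for small $\theta$. The identity $F_{\pi-\theta}(a,-b,s+\pi)=-F_\theta(a,b,s)$ reduces the case
$\theta\to\pi$ to this one, with the two viscosities exchanged. \qed

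\end{document}
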